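# The Navier–Stokes–Fourier limit of the Boltzmann equation with Maxwell boundary condition for large and ill-prepared data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo, Jung and Zhou proved the strong diffusive limit of the hard-sphere Boltzmann equation in a bounded domain, for every accommodation coefficient, when the data are small and have a bounded time derivative. We remove both restrictions and lower the required regularity to the critical level $H^{1/2}$. The kinetic solution exists and converges strongly as long as the fluid solution is strong. In the Dirichlet regime this includes ill-prepared data of any size. The main tool is an $L^2\to L^4$ smoothing estimate for the linearized equation, uniform in the Knudsen number and the accommodation coefficient.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^3$ be a bounded connected $C^3$ domain with outer normal $n$. Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. For $F=\mu+\varepsilon\sqrt\mu f$, the hard-sphere Boltzmann equation with accommodation coefficient $\alpha\in[0,1]$ is
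$$\mathcal Lf:=\partial_tf+\varepsilon^{-1}v\cdot\nabla f+\varepsilon^{-2}Lf=\varepsilon^{-1}\Gamma(f,f),\qquad f_-=f_+-\alpha Df .\tag{1.1}$$
Here $L$ is the linearized collision operator and $\Gamma$ is the symmetrized bilinear one. On $\gamma=\{x\in\partial\Omega,\ v\cdot n>0\}$, $f_+$ is the trace of $f$, $f_-(x,v)=f(x,v-2(v\cdot n)n)$, and
$$Df=f_+-P_\gamma f_+,\qquad P_\gamma f_+=\sqrt{2\pi\mu}\int_{v\cdot n>0}f\sqrt\mu\,v\cdot n\,dv .$$
The operator $D$ is an orthogonal projection in $L^2(\gamma;v\cdot n\,dv\,dS)$, whose norm is $|\cdot|_\gamma$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for $L^2_{x,v}$, and $\langle\cdot,\cdot\rangle$ for $L^2_v$. Fix $0<\beta<1/4$ and put $w=e^{\beta|v|^2}$, $\|f\|_w=\|wf\|_\infty$.

Let $P$ be the projection on $\ker L$, and $f^\perp=f-Pf$. We call $f$ *macroscopic* if $f=Pf$. With $p=\rho+\theta$ and $\vartheta=\theta-\frac25p$, write
$$Pf=\Big(\rho+u\cdot v+\theta\tfrac{|v|^2-3}2\Big)\sqrt\mu=\Big(p\tfrac{|v|^2}5+u\cdot v+\vartheta\tfrac{|v|^2-5}2\Big)\sqrt\mu=:[p,u,\vartheta].$$
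The three terms in the second expression are orthogonal.

### 1.2 Previous results

Assume $\alpha/(\sqrt{2\pi}\,\varepsilon)\to\lambda\in[0,\infty]$.

* **Renormalized solutions.** Weak convergence is due to Saint-Raymond [SR] and Jiang–Masmoudi [JM]. For ill-prepared data, [JM] proves strong convergence when $\alpha\sim\varepsilon^{1/2}$.
* **Strong solutions in bounded domains.** Esposito–Guo–Kim–Marra [EGKM] treat $\alpha=1$, and Ouyang–Wu [OW] treat inflow conditions, both for small prepared data. Medina [Me] gives a Cauchy theory for variable $\alpha$.
* **The best result for (1.1)** known to us is that of Guo–Jung–Zhou [GJZ]. They obtain global solutions converging in $L^2_{t,x,v}$ for every $\lambda$. Their hypotheses include smallness of $\|\partial_tf(0)\|+\|v\cdot\nabla\partial_tf(0)\|$ and of
$$\|f_0\|+\|v\cdot\nabla f_0\|+\varepsilon^{-1}\|f_0^\perp\|+(\alpha/\varepsilon)^{1/2}|Df_0|_\gamma+\varepsilon^{1/2}\|f_0\|_w .\tag{1.2}$$
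* **Large data.** Without boundary, Gallagher–Tristani [GT] reach the life span of the fluid solution, and Carrapatoso–Gallagher–Tristani [CGT] reach $H^{1/2}$ data. Both use Fourier analysis in $x$. In a half-space, Jang–Kim [JK] expand around smooth flows with specially prepared data.

### 1.3 Results

Let $\mathbb Q$ be the Helmholtz projection on gradients. Define:

* $\mathcal H=\{[p,u,\vartheta]\in L^2:\nabla p=0,\ \mathbb Qu=0\}$, with orthogonal projection $\Pi$.
* $\mathcal V$, the macroscopic $H^1$ functions with $u\cdot n=0$, with norm $\|a\|_{\mathcal V}=\|a\|_{H^1}+(\alpha/\varepsilon)^{1/2}|Da|_\gamma$.
* $\mathcal V_\lambda=\mathcal H\cap\mathcal V$, with the extra condition $u=\theta=0$ on $\partial\Omega$ if $\lambda=\infty$.
* $\mathcal N=\{a\in\mathcal V:v\cdot\nabla a=0\}$. Here $\rho,\theta$ are constant and $u$ is a rigid field tangent to $\partial\Omega$.

The limit problem for $f^*$ is that, for all $W\in\mathcal V_\lambda$,
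$$\frac d{dt}(f^*,W)+\int_\Omega\big(2\sigma\nabla^su-u\otimes u\big):\nabla u_W+\frac52\int_\Omega(\kappa\nabla\theta-u\theta)\cdot\nabla\theta_W+\lambda\int_{\partial\Omega}(u\cdot u_W+2\theta\theta_W)=0.\tag{1.3}$$
Here $\nabla^s$ is the symmetric gradient, $\sigma,\kappa$ are defined in §2, and the last term is omitted if $\lambda=\infty$. With $\bar\theta$ the mean of $\theta$, (1.3) reads
$$\partial_tu+u\cdot\nabla u+\nabla q=\sigma\Delta u,\qquad \operatorname{div}u=0,\qquad \partial_t\big(\theta-\tfrac25\bar\theta\big)+u\cdot\nabla\theta=\kappa\Delta\theta ,$$
with Navier–Robin or Dirichlet conditions, $\nabla(\rho+\theta)=0$, and $\int\rho$ constant.

The term $\frac25\partial_t\bar\theta$ is absent from the systems stated in [GJZ, JM]. Conservation of mass forces it, and it vanishes when $\lambda=0$. A nonlocal term of this kind was found in a low Mach number limit in [BFO].

A *Kato solution* is a solution $f^*\in C([0,T];\mathcal H)\cap L^2(0,T;\mathcal V_\lambda)$ for which $t^{1/8}\|f^*(t)\|_{L^4}$ is bounded and tends to $0$ as $t\to0$. It is *strong* if it is also bounded in $H^1$ on $[t_0,T]$ for each $t_0>0$. The usual strong solutions are of this type.

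We measure the data by
$$\mathcal K(\ell,g)=\inf_{a\in\mathcal V}\big(\|g-a\|+\ell\|a\|_{\mathcal V}\big).$$
Uniqueness for (1.1) is always meant among solutions with $\varepsilon\|f\|_w$ below a fixed small constant.

**Theorem 1.** There are $\varepsilon_0,\bar\eta,C>0$, depending only on $\Omega$ and $\beta$, with the following property. Suppose $\varepsilon\le\varepsilon_0$, $\alpha\in[0,1]$, $F_0\ge0$ and
$$\eta:=\sup_{\varepsilon\le\ell\le1}\ell^{-1/2}\mathcal K(\ell,f_0)+\varepsilon\|f_0\|_w\le\bar\eta .$$
Then (1.1) has a unique global solution, $F\ge0$, and
$$\|f(t)\|+\min(t,1)^{1/8}\|f(t)\|_{L^4_xL^2_v}+\varepsilon\|f(t)\|_w\le C\eta .$$

For large data we assume $f_0^\varepsilon=g^\varepsilon+h^\varepsilon$, where:

**(H1)** $\varepsilon\|g^\varepsilon\|_w\to0$, and $\mathcal K(\ell,g^\varepsilon)\le\ell^{1/2}\varrho(\ell)$ for $\varepsilon\le\ell\le1$, with $\varrho$ a fixed bounded function and $\varrho(0+)=0$.

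**(H2)** $Ph^\varepsilon=0$, and $\|h^\varepsilon\|_w+\|\langle v\rangle h^\varepsilon\|_{H^{1/2}_xL^2_v}$ is bounded.

**Theorem 2.** Let $\varepsilon\to0$ and $\alpha/(\sqrt{2\pi}\varepsilon)\to\lambda\in[0,\infty]$. Assume (H1), (H2) and $f^\varepsilon_0\to f_0$ in $L^2$.

**(a)** There is $T_0>0$ such that $f^\varepsilon$ exists on $[0,T_0]$ for small $\varepsilon$. It converges weak-$*$ in $L^\infty_tL^2$ to the unique Kato solution $f^*$ with $f^*(0)=\Pi f_0$, and $\Pi f^\varepsilon\to f^*$ in $L^2_{t,x,v}$.

**(b)** Assume $\lambda=\infty$ or $Pf_0\in\mathcal H$. If $f^*$ is a strong solution on $[0,T]$, then $f^\varepsilon$ exists on $[0,T]$ for small $\varepsilon$, and
$$\sup_{t_0\le t\le T}\|f^\varepsilon(t)-f^*(t)\|\to0\qquad\text{for every }t_0>0.\tag{1.4}$$
If $f_0\in\mathcal H$, one may take $t_0=0$.

**(c)** In (b), assume further that $f^*$ is strong for all time, $F_0^\varepsilon\ge0$ and $f_0^\varepsilon\perp\sqrt\mu$. If $\lambda=0$, assume also $f_0^\varepsilon\perp\mathcal N$. Then $f^\varepsilon$ is global for small $\varepsilon$, (1.4) holds with $T=\infty$, and $f^\varepsilon\to f^*$ in $L^2(\mathbb R_+;L^2)$.

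**What is new.**

* Theorem 2 requires no smallness and no time derivative. It covers every fixed $f_0$ with $wf_0\in L^\infty$, $\langle v\rangle f_0\in H^1_xL^2_v$ and $u=\theta=0$ on $\partial\Omega$. If $\lambda<\infty$, the condition $u\cdot n=0$ suffices. Sound waves and kinetic initial layers of order one are allowed.
* The regularity is critical: every bounded macroscopic $g\in H^{1/2}_{00}(\Omega)$ satisfies (H1).
* Ill-prepared data converge strongly in the whole range $\alpha\gg\varepsilon$.
* The convergence in (1.4) is uniform in time.

Data with zero mass flux for which (1.2) is merely *bounded* satisfy (H1); see Remark 3.2. The data of [GJZ] also have limit in $\mathcal H$ and satisfy the normalizations in (c), and small $H^1$ data give global strong fluid solutions. So the existence and convergence assertions of [GJZ] are special cases, with the corrected heat equation.

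We do not prove a rate or bounds on $\partial_tf$. For large sound waves with $\lambda<\infty$ we obtain only (a).

## 2. Preliminaries

Until §7, all constants are independent of $\varepsilon$ and $\alpha$. Put $\|f\|_\nu=\|\nu^{1/2}f\|$ and $\|f\|_*=\|\nu^{-1/2}f\|$. We use the following standard facts.

**Collisions** [G1, SR]. We have $L=\nu-K$, with $\nu\simeq\langle v\rangle$ and $(Lf,f)\gtrsim\|f^\perp\|_\nu^2$. The operator $\langle v\rangle K$ is bounded on $L^2_v$. For $\|\cdot\|_w$, $K$ is a norm limit of operators with bounded, compactly supported kernels. The operator $\Gamma$ and its gain part satisfy
$$\|\nu^{-1/2}\Gamma(f,g)\|_{L^2_v}\lesssim\|\nu^{1/2}f\|_{L^2_v}\|\nu^{1/2}g\|_{L^2_v},\qquad\|\nu^{-1}\Gamma(f,g)\|_w\lesssim\|f\|_w\|g\|_w .\tag{2.1}$$
Also $P\Gamma=0$, and $\Gamma(W,W)=\frac12L(W^2/\sqrt\mu)$ for macroscopic $W$.

Let $A=(v\otimes v-\frac13|v|^2I)\sqrt\mu$ and $B=\frac12v(|v|^2-5)\sqrt\mu$. Then $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$ are rapidly decreasing radial multiples of $A$ and $B$, and
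$$\langle A_{ij},\hat A_{kl}\rangle=\sigma(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}),\qquad\langle B_i,\hat B_j\rangle=\tfrac52\kappa\delta_{ij}.$$

**Inverse of the gradient.** On a bounded Lipschitz domain there are linear operators $R:H^s\to H^{s+1}$, for all real $s$, and $R_0$, smoothing, with
$$z=R\nabla z+R_0z.\tag{2.2}$$
For domains starlike with respect to a ball this is [CM, §3]. A partition of unity gives the general case.

**Bogovskii's operator** [FN, Appendix]. There is a bounded right inverse $\mathrm{Bog}$ of the divergence, from mean-zero $L^2$ to $H^1_0$. It satisfies $\|\mathrm{Bog}\operatorname{div}g\|\lesssim\|g\|$ when $g\cdot n=0$. We also use $H^2$ regularity for the Neumann problem; in particular $\mathbb Q$ is bounded on $H^1$.

**Traces.** Bounded solutions of transport equations have bounded traces and obey Green's formula, also in renormalized form [Mi].

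For macroscopic $W$, direct computation gives
$$v\cdot\nabla W=[\tfrac53\operatorname{div}u,\nabla p,0]+A:\nabla u+B\cdot\nabla\theta,\tag{2.3}$$
and $|DW|_\gamma\simeq\|(u,\theta)\|_{L^2(\partial\Omega)}$. For tangent velocities,
$$(DW,DW')_\gamma=(2\pi)^{-1/2}\int_{\partial\Omega}(u\cdot u'+2\theta\theta').\tag{2.4}$$

Bounded solutions of the linear problem are constructed in the first step of §5, which is independent of §§3–4. Suppose $\mathcal Lf=\varepsilon^{-1}g$ with $Pg=0$ and the boundary condition of (1.1). Green's formula gives
$$\frac d{dt}\|f\|^2+c\varepsilon^{-2}\|f^\perp\|_\nu^2+\frac\alpha\varepsilon|Df|_\gamma^2\le C\|g\|_*^2,\tag{2.5}$$
$$\frac d{dt}(f,W)=\varepsilon^{-1}(f,v\cdot\nabla W)-\frac\alpha\varepsilon(Df,DW)_\gamma\qquad(W\in\mathcal V).\tag{2.6}$$
In particular the linear semigroup $S(t)$ extends to a contraction of $L^2$.

Let $d$ be the distance to $\partial\Omega$. Fix a cutoff $\zeta$, equal to $1$ near $\partial\Omega$ and supported in a collar where $d\in C^3$. Put $V^\tau=\zeta(V-(V\cdot\nabla d)\nabla d)$. The trace inequalities on level sets of $d$ give
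$$\|\zeta e^{-cd/\delta}V\|^2\lesssim\delta\|V\|\|V\|_{H^1},\qquad\|\zeta e^{-cd/\delta}V\|_{L^4}\lesssim\delta^{1/4}\|V\|_{H^1}.\tag{2.7}$$

**Lemma 2.1.** Let $\varphi$ be smooth with $|\varphi(s)|\le e^{-cs/\delta}$, and let $V\in H^1$. Put $V_c=-\mathrm{Bog}\operatorname{div}(\varphi(d)V^\tau)\in H^1_0$. Then $\varphi(d)V^\tau+V_c$ is solenoidal, and $\delta^{-1}\|V_c\|+\|\nabla V_c\|\lesssim\|V\|_{H^1}$.

*Proof.* The gradient bound follows from $\operatorname{div}(\varphi(d)V^\tau)=\varphi(d)\operatorname{div}V^\tau$. Next, $V^\tau=\nabla d\times Y$ with $Y=\zeta V\times\nabla d$. For $\varphi_1(s)=\int_0^s\varphi=O(\delta)$,
$$\varphi(d)V^\tau=\operatorname{curl}(\varphi_1(d)Y)-\varphi_1(d)\operatorname{curl}Y .$$
The first term is the curl of an $H^1_0$ field, so its divergence and normal trace vanish. The second has norm $O(\delta\|V\|_{H^1})$. ∎

## 3. A kinetic Korn inequality

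Let $\mathcal T=\partial_s+v\cdot\nabla$. The next lemma uses no boundary condition.

**Lemma 3.1.** Let $f$ be defined on $\mathbb R_s\times\Omega\times\mathbb R^3$, with $N=\|f\|+\|\langle v\rangle^{-1}\mathcal Tf\|<\infty$; here the norms include $s$. Then $f=a+e$, with $a$ macroscopic and
$$\|a\|_{H^1_{s,x}}\lesssim N,\qquad\|e\|\lesssim\|f^\perp\|,\qquad\int_{\mathbb R\times\partial\Omega\times\mathbb R^3}e^2\frac{(v\cdot n)^2}{\langle v\rangle^2}\lesssim\|f^\perp\|N.\tag{3.1}$$
The same holds without the variable $s$.

*Proof.* Work first on $(0,2)\times\Omega$. Write $Pf=(z_0+z'\cdot v+z_4|v|^2)\sqrt\mu$ and $z=(z_0,z',z_4)$. The coefficients of $\mathcal TPf$ are
$$\mathcal Ez=(\partial_sz_0,\ \partial_sz'+\nabla z_0,\ \partial_sz_4I+\nabla^sz',\ \nabla z_4).$$
Let $\partial=(\partial_s,\nabla)$. Moments of $\mathcal TPf=\mathcal Tf-\mathcal Tf^\perp$ give $\mathcal Ez=G+\partial H$, with $\|G\|\lesssim N$ and $\|H\|\lesssim\|f^\perp\|$.

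Every third derivative of $z$ is a linear combination of second derivatives of $\mathcal Ez$. Indeed, $\nabla^2z'$ is a combination of $\nabla\nabla^sz'$, hence of $\partial\mathcal Ez$, and so is $\partial_s^2z'$. The second component of $\mathcal Ez$ then gives $\nabla^3z_0$, and the third gives $\partial_s^3z_4$. The remaining cases are immediate.

Applying (2.2) three times gives $z=\tilde R\mathcal Ez+\tilde R_0z$, where $\tilde R$ gains one derivative and $\tilde R_0$ is smoothing. Let $a$ have coefficients $\tilde RG+\tilde R_0z$. The first two bounds follow. They pass to $\mathbb R$ by a partition of unity in $s$, and to the stationary case by averaging in $s$.

Finally, $\|\langle v\rangle^{-1}\mathcal Te\|\lesssim N$. Extend $n$ to a $C^1$ field, multiply $\mathcal Te$ by $\langle v\rangle^{-2}(v\cdot n)e$, and integrate. ∎

Define
$$\|f\|_Z=\inf_{f=f_1+f_2}\big(\|\nu^{1/2}f_1\|_{L^4_xL^2_v}+\varepsilon^{-3/4}\|f_2\|\big).$$
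Lemma 3.1 and the Gagliardo–Nirenberg inequality give, for $\varepsilon\le\delta\le1$,
$$\|f\|_Z\lesssim\delta^{-3/4}\|f\|+\delta^{1/4}\big(\|\langle v\rangle^{-1}v\cdot\nabla f\|+\varepsilon^{-1}\|f^\perp\|\big).\tag{3.2}$$

**Remark 3.2.** Suppose (1.2) is at most $M$ and $f_0$ has zero mass flux, as it does if it satisfies the boundary condition. Lemma 3.1 gives $f_0=a+e$ with
$$\|a\|_{H^1}+\varepsilon^{-1}\|e\|+\varepsilon^{-1/2}\|u_a\cdot n\|_{L^2(\partial\Omega)}\lesssim M,\qquad|Da|_\gamma\lesssim|Df_0|_\gamma+\sqrt\varepsilon M .$$
Subtract $\zeta e^{-d/\varepsilon}(u_a\cdot\nabla d)\nabla d$ from $u_a$. This correction is $O(\varepsilon M)$ in $L^2$ and $O(M)$ in $H^1$. Hence $\mathcal K(\ell,f_0)\lesssim M\ell$ for $\ell\ge\varepsilon$.

## 4. The smoothing estimate

**Theorem 3.** Uniformly in small $\varepsilon$ and in $\alpha\in[0,1]$,
$$\|S(t)f_0\|_Z\lesssim(t+\varepsilon^2)^{-3/8}\|f_0\|\qquad(0\le t\le2),\tag{4.1}$$
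$$\|S(t)a\|_Z\lesssim\ell^{-3/4}\|a\|+\ell^{1/4}\|a\|_{\mathcal V}\qquad(t\ge0,\ a\in\mathcal V,\ \varepsilon\le\ell\le1).\tag{4.2}$$

The difficulty is that sound waves create thin viscous layers, which are large in $H^1$. We decompose in time frequency and subtract these layers explicitly.

Consider, for $t\in\mathbb R$,
$$\mathcal Lf=G,\qquad f_-=f_+-\alpha D(f+J),\tag{4.3}$$
with $\sup_t\|f\|_w<\infty$. Let $\Pi_s f=[0,(1-\mathbb Q)u,\vartheta]$, and define
$$Uf=\big[\,p+R\operatorname{div}\langle A,f\rangle,\ \mathbb Qu,\ 0\,\big].$$
The conservation laws are
$$\varepsilon\partial_t\rho+\operatorname{div}u=\varepsilon\rho_G,\qquad u\cdot n=0,\qquad\varepsilon\partial_tu+\nabla p+\operatorname{div}\langle A,f\rangle=\varepsilon u_G .$$
By (2.2), the pressure of $Uf$ equals $R_0p+\varepsilon R(u_G-\partial_tu)$. Together with Neumann regularity, this gives
$$\|Uf\|\lesssim\|f\|,\qquad\|Uf\|_{H^1}\lesssim\|f\|+\varepsilon\|\partial_tf\|+\varepsilon\|G\|.\tag{4.4}$$

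**Proposition 4.1.** There is $c_0>0$ with the following property. Let $\varepsilon/c_0\le\delta\le c_0$ and $\omega=\delta^{-2}$. Let $f$ solve (4.3), with time spectrum in $\{\omega/2\le|\xi|\le2\omega\}$. Suppose that for all $t$
$$(1+\varepsilon\omega)\|f\|+\varepsilon\|G\|+\delta\|\Pi_sG\|+(\alpha/\varepsilon)^{1/2}|DJ|_\gamma\le N.$$
Then $\sup_t\|f-Uf\|_Z\lesssim\delta^{1/4}N$.

*Proof.* Put $N_0=\sup_t\|f\|$, so that $N_0\le N$ and $\varepsilon N_0\le\delta^2N$. By (4.4) and Bernstein's inequality, $\|Uf\|_{H^1}\lesssim N$.

**Step 1: the layers.** Let $V=\mathbb Qu$ and
$$\Lambda=\frac{2\alpha}{(2-\alpha)\sqrt{2\pi}\,\varepsilon}.$$
Define $b^{(k)}$ by applying to $V^\tau$ the Fourier multiplier in time
$$-\frac{\Lambda}{\Lambda+\sigma z}(-z)^ke^{-zd(x)},\qquad z=\sqrt{i\xi/\sigma},\quad\operatorname{Re}z>0 .$$
Write $b,b',b''$ for $k=0,1,2$. These fields are orthogonal to $\nabla d$, and
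$$\partial_tb=\sigma b''\ \text{ in }\Omega,\qquad\sigma b'=\Lambda(V+b)\ \text{ on }\partial\Omega.\tag{4.5}$$

Cut the multiplier off smoothly to $|\xi|\simeq\omega$. Since $\arg z=\pm\pi/4$, two integrations by parts bound its kernel by
$$C\delta^{-k}e^{-cd/\delta}\,\omega(1+\omega|t|)^{-2},$$
uniformly in $\Lambda\ge0$. Using (2.7) and the trace inequality, we get
$$\begin{gathered}\|b^{(k)}\|\lesssim\delta^{-k}N_0,\qquad\|\nabla b^{(k)}-b^{(k+1)}\otimes\nabla d\|\lesssim\delta^{-k}N,\\ \|b^{(k)}\|_{L^4}\lesssim\delta^{1/4-k}N,\qquad\|b'\|^2_{L^2(\partial\Omega)}\lesssim\delta^{-2}N_0N\le N^2/\varepsilon.\end{gathered}\tag{4.6}$$
By Lemma 2.1 and Minkowski's inequality, $b_c=-\mathrm{Bog}\operatorname{div}b$ satisfies $\delta^{-1}\|b_c\|+\|\nabla b_c\|\lesssim N$.

Next put
$$\Sigma=-\varepsilon\sigma(b'\otimes\nabla d+\nabla d\otimes b'),\qquad\tilde p=p+R\operatorname{div}(\langle A,f\rangle-\Sigma).$$
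By (4.6), $\|R\operatorname{div}\Sigma\|\lesssim\varepsilon N_0/\delta\le\delta N$ and $\|R\operatorname{div}\Sigma\|_{H^1}\lesssim N$. So $\|\tilde p\|\lesssim N_0$ and $\|\tilde p\|_{H^1}\lesssim N$.

Define $\psi^{(k)}$ as $b^{(k)}$, with $(\sigma,\Lambda,V^\tau)$ replaced by $(\kappa,\frac45\Lambda,\frac25\zeta\tilde p)$. It satisfies the bounds (4.6), and
$$\partial_t\psi=\kappa\psi''\ \text{ in }\Omega,\qquad\kappa\psi'=\tfrac45\Lambda(\tfrac25\tilde p+\psi)\ \text{ on }\partial\Omega.\tag{4.7}$$

Set
$$\Phi_0=[\tilde p,\,V+b+b_c,\,\psi],\qquad\Phi_1=-\hat A:(b'\otimes\nabla d)-\psi'\hat B\cdot\nabla d,$$
and let $\Phi=\Phi_0+\varepsilon\Phi_1$, $r=f-\Phi$. The bounds above give $\|\Phi-Uf\|_Z\lesssim\delta^{1/4}N$. It remains to bound $r$.

By construction $\mathbb Qu_r=0$. Since $\Sigma=\langle A,\Phi\rangle$, we also have $p_r=-R\operatorname{div}\langle A,r\rangle$. Therefore
$$\|r-\Pi_sr\|\lesssim\|r^\perp\|.\tag{4.8}$$

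**Step 2: the interior error.** We claim
$$\varepsilon\|\mathcal Lr\|+\delta\|\Pi_s\mathcal Lr\|\lesssim N.\tag{4.9}$$
Write
$$\varepsilon\mathcal L\Phi=\varepsilon\partial_t\Phi+(v\cdot\nabla\Phi_0+L\Phi_1)+\varepsilon v\cdot\nabla\Phi_1 .$$
The first and last terms are $O(\varepsilon\delta^{-2}N_0+\varepsilon\delta^{-1}N)=O(N)$. In the middle term, the contributions of $b'$ and $\psi'$ cancel by (2.3), which leaves $O(N)$.

The velocity and the $\vartheta$-component of $\mathcal L\Phi$ are
$$\partial_tV+\varepsilon^{-1}\nabla\tilde p+(\partial_tb-\sigma b'')+O(N/\delta),\qquad(\partial_t\psi-\kappa\psi'')+O(N/\delta).$$
The brackets vanish and $\Pi_s$ removes the gradients. This proves (4.9).

Put
$$E(t)=N+\varepsilon^{-1}\|r^\perp\|+\|r\|+\varepsilon\|\partial_tr\| .$$
By (4.9), $\|\langle v\rangle^{-1}v\cdot\nabla r\|\lesssim E$. At each time Lemma 3.1 gives $r=a+e$, with $\|a\|_{H^1}\lesssim E$ and $\|e\|\lesssim\varepsilon E$. The trace of $e$ is $O(\sqrt\varepsilon E)$ in the norm of (3.1).

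**Step 3: the boundary error.** On $\partial\Omega$, $\Phi_0$ is even and $\Phi_1$ is odd under specular reflection, and $P_\gamma\Phi_1=0$. So the defect of $\Phi$ in the boundary condition is
$$m:=\Phi_+-\Phi_--\alpha D\Phi=(2-\alpha)\varepsilon\Phi_1-\alpha D\Phi_0,\qquad Dm=m .$$
For macroscopic $W$ with $u_W\cdot n=0$, formula (2.4) gives
$$\begin{aligned}(m,W)_\gamma={}&\frac{(2-\alpha)\varepsilon}2\int_{\partial\Omega}\big(\sigma b'\cdot u_W+\tfrac52\kappa\psi'\theta_W\big)\\&-\frac\alpha{\sqrt{2\pi}}\int_{\partial\Omega}\big((V+b)\cdot u_W+2(\tfrac25\tilde p+\psi)\theta_W\big).\end{aligned}$$
This vanishes by (4.5) and (4.7). The same identities and (4.6) give $\|\langle v\rangle m\|_{L^2(dS\,dv)}\lesssim\sqrt\varepsilon N$.

Since $r$ has zero mass flux, $u_a\cdot n$ is minus the mass flux of $e$. It is thus $O(\sqrt\varepsilon E)$ in $L^2(\partial\Omega)$. The rest of $a$ is orthogonal to $m$. Hence $|(r_+,m)_\gamma|\lesssim\varepsilon NE$.

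Now $r_-=P_\gamma r_++(1-\alpha)Dr-\alpha DJ+m$. By convexity,
$$|r_-|_\gamma^2-|r_+|_\gamma^2\le\alpha|DJ|_\gamma^2+2|(r_+,m)_\gamma|+2\alpha|DJ|_\gamma|m|_\gamma+|m|_\gamma^2\lesssim\varepsilon NE.$$
With (4.8) and (4.9), Green's formula gives
$$\frac d{dt}\|r\|^2+c\varepsilon^{-2}\|r^\perp\|^2\lesssim N(E+\delta^{-1}\|r\|).\tag{4.10}$$

**Step 4: using the oscillation in time.** For $M\ge1$ let
$$\|g\|_{\rm av}^2=\sup_{|I|=M\delta^2}\frac1{|I|}\int_I\|g(t)\|^2dt,\qquad\mathsf x=\delta^{-1}\|r\|_{\rm av},\qquad\mathsf y=\varepsilon^{-1}\|r^\perp\|_{\rm av}.$$
Both numbers are finite. Convolution in time acts on $\|\cdot\|_{\rm av}$ with norm at most the $L^1$ norm of the kernel. So the constants below do not depend on $M$. In particular $\|E\|_{\rm av}\lesssim N+\mathsf y+c_0\mathsf x$.

Multiply (4.10) by a cutoff adapted to $I$ and integrate. This gives
$$\mathsf y^2\lesssim M^{-1}\mathsf x^2+N(N+\mathsf x+\mathsf y).\tag{4.11}$$

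Conversely, let $W=\Pi_sW\in H^1_0$. By (2.3),
$$(\partial_tr,W)=(\mathcal Lr,W)+\varepsilon^{-1}(r^\perp,v\cdot\nabla W).$$
The spectral condition gives $r=k*\partial_tr$ with $\|k\|_{L^1}\lesssim\delta^2$. Therefore
$$|(r(t),W)|\lesssim\delta E_1(t)\big(\|W\|+\delta\|\nabla W\|\big),\qquad E_1=N+\delta^{-2}|k|*\varepsilon^{-1}\|r^\perp\|,\tag{4.12}$$
and $\|E_1\|_{\rm av}\lesssim N+\mathsf y$.

Fix $t$. Let $a_1=\Pi_sa=[0,u_1,\vartheta_1]$ and $y=\|a_1\|$. Then $\|a_1\|_{H^1}\lesssim E$, and $\|r-a_1\|\lesssim\varepsilon E$ by (4.8). Take
$$W=\big[0,\ u_1-e^{-d/\delta}u_1^\tau-(u_1)_c,\ (1-\zeta e^{-d/\delta})\vartheta_1\big],$$
where $(u_1)_c$ is the corrector of Lemma 2.1. This $W$ is admissible in (4.12), and
$$\|W-a_1\|\lesssim(\delta Ey)^{1/2}+\delta E,\qquad\|W\|+\delta\|\nabla W\|\lesssim y+\delta E.$$
Hence
$$y^2=(a_1,a_1-W)+(a_1-r,W)+(r,W)\lesssim y(\delta Ey)^{1/2}+\delta(E+E_1)(y+\delta E).$$
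Young's inequality gives $\|r\|\lesssim\delta(E+E_1)$, so $\mathsf x\lesssim N+\mathsf y+c_0\mathsf x$.

Choose $c_0$ small and then $M$ large. With (4.11) we get $\mathsf x+\mathsf y\lesssim N$. Since $r$ is band-limited, these averaged bounds give $\sup_t(\delta^{-1}\|r\|+E)\lesssim N$. Now (3.2) yields $\|r\|_Z\lesssim\delta^{1/4}N$. ∎

**Proposition 4.2.** Let $\varepsilon\le\ell\le1$. Let $f$ solve (4.3) with compact support in time. Suppose that for all $t$ and all $h>0$,
$$\ell^{-1}\|f\|+\varepsilon\|G\|+\ell\|\Pi_sG\|+(\alpha/\varepsilon)^{1/2}|DJ|_\gamma\le N,$$
$$\|f^\perp\|_{L^2_{t,x,v}}\le\varepsilon\ell N,\qquad\|f(t+h)-f(t)\|\le(h/\varepsilon+\varepsilon)N .$$
Then $\sup_t\|f\|_Z\lesssim\ell^{1/4}N$.

*Proof.* If $\ell\le\varepsilon/c_0^2$, use $\|f\|_Z\le\varepsilon^{-3/4}\|f\|$. Otherwise put $\omega_j=2^j(c_0\ell)^{-2}$, and let $j_*$ be the last index with $\omega_j\le c_0^2\varepsilon^{-2}$. Let $f^j$ be a smooth frequency truncation of $f$ in time, with symbol $1$ for $|\xi|\le\omega_j$ and $0$ for $|\xi|\ge2\omega_j$. The last hypothesis gives
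$$\varepsilon\omega_j\|f-f^j\|+\varepsilon\|\partial_tf^j\|\lesssim N\qquad(0\le j\le j_*).$$

*High frequencies.* We have $\|f-f^{j_*}\|\lesssim\varepsilon N$, so its $Z$ norm is $O(\varepsilon^{1/4}N)$.

*Low frequencies.* Bernstein's inequality gives $\|(f^0)^\perp\|\lesssim\varepsilon N$. The equation then gives $\|\langle v\rangle^{-1}v\cdot\nabla f^0\|\lesssim N$. Apply (3.2) with $\delta=\ell$.

*Middle frequencies.* Proposition 4.1 applies to each $f^j-f^{j-1}$, and $\sum_j\omega_j^{-1/8}\lesssim\ell^{1/4}$. What remains is $U(f^{j_*}-f^0)$. By (4.4) it is $O(\ell N)$ in $L^2$ and $O(N)$ in $H^1$, hence $O(\ell^{1/4}N)$ in $L^4$. ∎

*Proof of Theorem 3.* By density we may assume $\|f_0\|_w$ and $\|a\|_w$ finite.

For (4.1) it suffices to take $t=\ell^2$ with $\varepsilon\le\ell\le1$. Put $\tau=\ell^2/2$. Apply Lemma 3.1, with $s=t/\varepsilon$, to $\chi_1(t/\tau)S(t)f_0$, where $\chi_1\in C_c^\infty(0,3)$ equals $1$ on $[\frac12,2]$. By (2.5),
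$$\int_{\tau/2}^\tau\|S(t+h)f_0-S(t)f_0\|^2dt\lesssim(h/\varepsilon+\varepsilon)^2\|f_0\|^2\qquad(0<h\le\tau).$$
The integrand is nonincreasing in $t$. Therefore
$$\|S(t+h)f_0-S(t)f_0\|\lesssim\ell^{-1}(h/\varepsilon+\varepsilon)\|f_0\|\qquad(t\ge\tau).$$
This bound is trivial for $h>\tau$. Now apply Proposition 4.2 to $\chi(t/\ell^2)S(t)f_0$, where $\chi\in C_c^\infty(\frac12,2)$ and $\chi(1)=1$. Here $J=0$ and $N=C\ell^{-1}\|f_0\|$. This proves (4.1).

For (4.2), the case $t\ge\ell^2$ follows from (4.1). Put $r=S(t)a-a$. It solves (4.3) for $t>0$, with $G=-\varepsilon^{-1}v\cdot\nabla a$ and $J=a$. By (2.3), $\Pi_sG=0$. Also
$$\frac d{dt}\|r\|^2\le2\|G\|\|r\|+\frac\alpha\varepsilon|Da|_\gamma^2 .$$
Hence
$$\|r(t+h)-r(t)\|\le\|r(h)\|\lesssim(h/\varepsilon+\sqrt h)\|a\|_{\mathcal V}\lesssim(h/\varepsilon+\varepsilon)\|a\|_{\mathcal V}.$$
Apply Proposition 4.2 to $1_{t>0}\chi(t/\ell^2)r$, where now $\chi=1$ on $[0,1]$, with $N=C(\ell^{-1}\|a\|+\|a\|_{\mathcal V})$. The function $a$ itself obeys (4.2) by the Gagliardo–Nirenberg inequality. ∎

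## 5. The pointwise estimate

We use Guo's double Duhamel argument [G1] and the stretching idea of [GJZ].

**Proposition 5.1.** For small $\varepsilon$, bounded solutions of $\mathcal Lf=G$ with the boundary condition of (1.1) satisfy
$$\|f(t)\|_w\lesssim e^{-ct/\varepsilon^2}\|f(0)\|_w+\sup_{s\le t}e^{-c(t-s)/\varepsilon^2}\big(\varepsilon^{-3/4}\|f(s)\|_Z+\varepsilon^2\|\nu^{-1}G(s)\|_w\big).$$
Also $\|S(t)f_0\|_w\le Ce^{Ct/\varepsilon^2}\|f_0\|_w$.

*Proof.* Use the variables $\tau=t/\varepsilon^2$ and $y=x/\varepsilon$.

**Step 1: a supersolution.** Extend $n$ to a $C^1$ field with $|n|\le1$, and put
$$\Psi=w^{-1}+C_1\sqrt\mu\,\big(1-\langle v\rangle^{-1}v\cdot n\big)\simeq w^{-1}.$$
For $C_1$ large, $\Psi_-\ge\Psi_+$ and $\Psi_-\ge C_1\sqrt\mu\ge P_\gamma\Psi_+$. For small $\varepsilon$, $|v\cdot\nabla_y\Psi|\le\nu\Psi/4$. Thus, for small $c$, the function $e^{-2c\tau}\Psi$ is a supersolution for $\partial_\tau+v\cdot\nabla_y+\nu$ with source $\frac12\nu e^{-2c\tau}\Psi$, for every $\alpha$.

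Solve this damped transport problem by summing over the number of reflections. The series is dominated by the supersolution. We obtain a positive semigroup $\mathcal G$ with
$$\|\mathcal G(\tau)f\|_w\lesssim e^{-2c\tau}\|f\|_w,\qquad\|\mathcal G*g(\tau)\|_w\lesssim\sup_{s\le\tau}e^{-c(\tau-s)}\|\nu^{-1}g(s)\|_w .$$
Adding the bounded operator $K$ gives existence and the exponential bound. Uniqueness follows from the energy inequality.

**Step 2: a gain of integrability.** We claim that for $\eta>0$, $M>1$, $M^{-1}\le\tau\le M$ and small $\varepsilon$,
$$\|K\mathcal G(\tau)Kf\|_w\le\eta\|f\|_w+C_{\eta,M}\sup_y\|f\|_{L^2(B_1(y)\times\mathbb R^3)}.\tag{5.1}$$
Approximate $K$ by bounded kernels supported in velocities of size at most $v_0$. It then suffices to show, for $\varphi=\varphi(y)\ge0$ and any $\eta'>0$, that
$$\int_{|v|\le v_0}\mathcal G(\tau)(\varphi1_{|v|\le v_0})(y,v)\,dv\le\eta'\|\varphi\|_\infty+C\sup_{y'}\|\varphi\|_{L^1(B_1(y'))}.$$
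The integrand is $O(\|\varphi\|_\infty)$, so sets of velocities of small measure may be discarded. Rays that miss the boundary are handled by the substitution $z=y-\tau v$.

If some ray hits the boundary, then on any ball of fixed radius around $y$ the boundary is a graph over a plane $n_0^\perp$, with slope and curvature $O(\varepsilon)$. Fix a small $\iota>0$ and discard $|v\cdot n_0|<\iota$. A remaining ray hits the boundary at $y_1=y-\tau_1v$, and its specular continuation does not return within time $M$. Transversality makes $y_1$ a Lipschitz function of $v$, uniformly in $\varepsilon$.

The specular endpoint is $z-2((z-y_1)\cdot n(y_1))n(y_1)$. As a function of $z$, it differs from the reflection in $n_0^\perp$ by a map with Lipschitz constant $O(\varepsilon)$. It is therefore bi-Lipschitz, and we can change variables.

For the diffuse part, discard also $0\le\tau-\tau_1<\iota$. This set has measure $O(\iota)$, since $z$ then lies within $v_0\iota$ of the boundary. In the integral over the new velocity $v'$, discard $|v'|>1/\iota$ and $v'\cdot n_0<\iota$. The remaining rays are free, and $v'\mapsto y_1-(\tau-\tau_1)v'$ has Jacobian at least $\iota^3$. This proves (5.1).

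**Step 3: conclusion.** With $f_1=\mathcal Gf(0)+\mathcal G*\varepsilon^2G$,
$$f=f_1+\mathcal G*Kf_1+\mathcal G*(K\mathcal GK)*f .$$
In the last term, the times outside $[M^{-1},M]$ in $K\mathcal GK$ contribute a small multiple of $\sup_se^{-c(\tau-s)}\|f(s)\|_w$. Use (5.1) for the other times and absorb the small terms. By scaling, the local $L^2$ norm in (5.1) is $O(\varepsilon^{-3/4}\|f\|_Z)$. ∎

## 6. The nonlinear problem

Following Kato [K], define for $T\le2$
$$\|f\|_Y=\|f\|_Z+\varepsilon^{3/4}\|f\|_w,\qquad\|f\|_{X_T}=\sup_{t\le T}(t+\varepsilon^2)^{1/8}\|f(t)\|_Y .$$
Note that $\varepsilon\|f(t)\|_w\le\|f\|_{X_T}$. Proposition 5.1 and (4.1) give
$$\|Sf_0\|_{X_T}\lesssim\varepsilon\|f_0\|_w+\sup_{t\le T}(t+\varepsilon^2)^{1/8}\|S(t)f_0\|_Z,\tag{6.1}$$
$$\|S(t)f_0\|_Y\lesssim(t+\varepsilon^2)^{-3/8}\big(\|f_0\|+\varepsilon^{3/2}\|f_0\|_w\big).\tag{6.2}$$

**Lemma 6.1.** Let $\mathcal B(f,g)(t)=\varepsilon^{-1}\int_0^tS(t-s)\Gamma(f,g)\,ds$. Then
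$$\|\mathcal B(f,g)\|_{X_T}+\sup_{t\le T}t^{-1/4}\|\mathcal B(f,g)(t)\|\lesssim\|f\|_{X_T}\|g\|_{X_T}.$$

*Proof.* If $f=f_1+f_2$, then $|f|\le|f_1|+f_3$ with $f_3=\min(|f_2|,|f|)$. Moreover $\|\nu^{1/2}f_3\|_{L^4_xL^2_v}^2\lesssim\|f_2\|\|f\|_w$. With (2.1), this gives
$$\|\nu^{1/2}f\|_{L^4_xL^2_v}\lesssim\|f\|_Y,\qquad\|\Gamma(f,g)\|_*\lesssim\|f\|_Y\|g\|_Y.\tag{6.3}$$

Normalize $\|f\|_{X_T}=\|g\|_{X_T}=1$, so that $\|\Gamma(s)\|_*\lesssim(s+\varepsilon^2)^{-1/4}$. The $L^2$ bound follows from (2.5).

Split $[0,t)$ into the intervals $I_k=[t-2^{-k}t,\,t-2^{-k-1}t)$. Use (2.5) on $I_k$ and (4.1) afterwards:
$$\|\mathcal B(t)\|_Z\lesssim\sum_{k\ge0}(2^{-k}t+\varepsilon^2)^{-3/8}\Big(\int_{I_k}\|\Gamma\|_*^2\Big)^{1/2}\lesssim(t+\varepsilon^2)^{-1/8}.$$
Proposition 5.1 bounds $\varepsilon^{3/4}\|\mathcal B\|_w$, because
$$\varepsilon^{7/4}\|f\|_w\|g\|_w\le\varepsilon^{1/4}(s+\varepsilon^2)^{-1/4}\le(s+\varepsilon^2)^{-1/8}.\qquad∎$$

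**Local solutions.** By contraction, there is $\eta_*>0$ such that if $T\le1$ and $\eta=\|Sf_0\|_{X_T}\le\eta_*$, then (1.1) has a solution $f=Sf_0+\mathcal B(f,f)$ on $[0,T]$. It satisfies
$$\|f\|_{X_t}\le2\|Sf_0\|_{X_t}\qquad(t\le T).\tag{6.4}$$
Extend $f$ by zero for $t>T$. Then $S(s)f(T)=S(T+s)f_0+\mathcal B(f,f)(T+s)$. Hence
$$\sup_{s\le1}\|S(s)f(T)\|_Y\lesssim T^{-3/8}\big(\|f_0\|+\varepsilon^{1/2}\eta+\eta^2\big).\tag{6.5}$$

*Uniqueness.* The difference $z$ of two solutions $f,f'$ satisfies (2.5) with right side $C\|f+f'\|_w^2\|z\|_\nu^2$. If $\varepsilon\|f+f'\|_w$ is small, the part $z^\perp$ is absorbed. Gronwall's lemma gives $z=0$.

*Positivity.* Let $z=\max(-F,0)/\sqrt\mu$. The collision frequency of $F$ is at least $\nu/2$, and $|F|\le\mu+2\eta_*\sqrt\mu\,w^{-1}$. The gain term satisfies $-Q^+(F,F)\le Q^+(\sqrt\mu z,|F|)+Q^+(|F|,\sqrt\mu z)$. Also $|z_-|_\gamma\le|z_+|_\gamma$. Therefore
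$$\varepsilon^2\tfrac d{dt}\|z\|^2+\|z\|_\nu^2\le C\|z\|^2+C\eta_*\|z\|_\nu^2 .$$
So $F_0\ge0$ implies $F\ge0$.

**Lemma 6.2.** Under the hypothesis of Theorem 1, $\|Sf_0\|_{X_1}+\|f_0\|\lesssim\eta$. Under (H1) and (H2),
$$\lim_{T\to0}\limsup_{\varepsilon\to0}\|Sf_0^\varepsilon\|_{X_T}=0.\tag{6.6}$$

*Proof.* By (6.1), only the $Z$ norm needs a bound. Let $a_k$ nearly attain $\mathcal K(2^{-k},g)$. For $t\le1$, let $j$ be the largest integer with $2^{-j}\ge\max(\sqrt t,\varepsilon)$. Write
$$g=a_0+\sum_{k=1}^j(a_k-a_{k-1})+(g-a_j).$$
Use (4.1) on the last term and (4.2), with $\ell=2^{-k}$, on the others:
$$(t+\varepsilon^2)^{1/8}\|S(t)g\|_Z\lesssim\sum_{k=0}^j2^{-(j-k)/4}\,2^{k/2}\mathcal K(2^{-k},g).$$
This proves the first assertion and handles $g^\varepsilon$.

Now let $h=h^\varepsilon$. Mollify it in $x$ and cut it off near $\partial\Omega$, both at scale $\varepsilon$. The result $\tilde h$ satisfies $P\tilde h=0$ and
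$$\|h-\tilde h\|+\varepsilon\|\langle v\rangle\nabla\tilde h\|\lesssim\sqrt\varepsilon .$$
Since $\tilde h$ vanishes near the boundary,
$$S(t)\tilde h=e^{-tL/\varepsilon^2}\tilde h-\varepsilon^{-1}\int_0^tS(t-s)\,v\cdot\nabla e^{-sL/\varepsilon^2}\tilde h\,ds.\tag{6.7}$$
On $(\ker L)^\perp$ the semigroup $e^{-sL}$ decays exponentially, also with the weight $\langle v\rangle$. So (4.1) gives
$$(t+\varepsilon^2)^{1/8}\|S(t)h\|_Z\lesssim(t+\varepsilon^2)^{1/8}+(1+t/\varepsilon^2)^{-1/4}.$$
For $t\le M\varepsilon^2$, the left side is also $O(\varepsilon^{1/4}e^{CM})$ by Proposition 5.1. Let $\varepsilon\to0$, then $M\to\infty$, then $T\to0$. ∎

**Proposition 6.3.** Suppose $F_0\ge0$, and $\varepsilon$ and $\eta=\|Sf_0\|_{X_1}+\|f_0\|$ are small. Then $f$ is global and $\sup_t\|f\|\lesssim\eta$. The numbers $\eta_k=\|Sf(k)\|_{X_1}$ satisfy
$$\eta_k\lesssim\eta,\qquad\eta_{k+1}\le C\|f(k)\|+\tfrac12\eta_k.\tag{6.8}$$

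*Proof.* While $\eta_k$ is small, the solution extends to $[k,k+1]$, and (6.5) gives the recursion.

By the H-theorem, with Jensen's inequality at the wall,
$$H(t):=\varepsilon^{-2}\iint\big(F\log(F/\mu)-F+\mu\big)\le H(0)\le\|f_0\|^2 .$$
For our bounded solutions this follows by testing with $\log(F/\mu+\iota)$ and letting $\iota\to0$.

As in [G2], let $\mathcal O=\{\varepsilon|f|>\sqrt\mu\}$. Then
$$\|f1_{\mathcal O^c}\|^2+\varepsilon^{-1}\iint_{\mathcal O}\sqrt\mu|f|\lesssim H,\qquad\|P(f1_{\mathcal O})\|^2\lesssim\|f\|_w\iint_{\mathcal O}\sqrt\mu|f| .$$
Since $\varepsilon\|f\|_w\lesssim1$, we get $\|Pf\|\lesssim\|f_0\|$. Then (2.5) and (6.3) give
$$\tfrac d{dt}\|f\|^2+c\varepsilon^{-2}\|f\|^2\lesssim\varepsilon^{-2}\|f_0\|^2+\|f\|_Y^4 .$$
So $\|f(t)\|\lesssim\|f_0\|+\max_{j\le k}\eta_j^2$ for $t\le k+1$. Induction on $k$ finishes the proof. ∎

*Proof of Theorem 1.* Combine Lemma 6.2, Proposition 6.3, (6.3) and (6.4). For the $L^4$ bound just after the positive integer times, repeat the argument from $t=\frac12$, using (6.5). ∎

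## 7. The limit on a short interval

From now on constants may depend on $\lambda$.

**Proposition 7.1.** Suppose $f_0^\varepsilon\to f_0$ in $L^2$, (6.6) holds, $T\le1$, and $\limsup\|Sf_0^\varepsilon\|_{X_T}<\eta_*$. Then the conclusions of Theorem 2(a) hold on $[0,T]$. If $\lambda=\infty$ or $Pf_0\in\mathcal H$, then (1.4) holds, with $t_0=0$ when $f_0\in\mathcal H$.

*Proof.* Write $f=f^\varepsilon$. We pass to subsequences freely; Step 4 shows that the limit is unique.

**Step 1: compactness.** By (6.3) and (6.4), $\|\Gamma(f,f)\|_*^2\lesssim t^{-1/2}$. So the energy and the integrated dissipation in (2.5) are bounded.

Choose $\chi\in C_c^\infty(0,T)$, equal to $1$ on $[\varepsilon,T-\varepsilon]$, with $|\chi'|\lesssim1/\varepsilon$. Lemma 3.1 with $s=t/\varepsilon$ gives
$$\chi f=a+e,\qquad\|a\|_{L^2_tH^1}+\varepsilon\|\partial_ta\|_{L^2}\lesssim1,\qquad\|e\|_{L^2}\lesssim\varepsilon,\tag{7.1}$$
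and the trace of $e$ is $O(\sqrt\varepsilon)$. Thus $f-a\to0$ in $L^2_{t,x,v}$. Along a subsequence, $a\rightharpoonup f^*$ in $L^2_tH^1$, and $u^*\cdot n=0$. If $\lambda=\infty$, then $|Df|_\gamma\to0$ in $L^2_t$, and therefore
$$(u_a,\theta_a)\to0\quad\text{in }L^2((0,T)\times\partial\Omega).\tag{7.2}$$
Multiplying (2.6) by $\varepsilon$ shows that $\operatorname{div}u^*=0$ and $\nabla p^*=0$. So $f^*\in L^2_t\mathcal V_\lambda$.

For $W\in\mathcal V_\lambda$, (2.3) gives $P(v\cdot\nabla W)=0$. Hence $\frac d{dt}(f,W)$ is bounded in $L^2_t$. As $\mathcal V_\lambda$ is dense in $\mathcal H$,
$$\Pi f\to f^*\ \text{ in }C([0,T];L^2\text{-weak}),\qquad f^*(0)=\Pi f_0.\tag{7.3}$$
Since $\Pi a$ is bounded in $L^2_tH^1$, Rellich's theorem gives $\Pi f\to f^*$ in $L^2_{t,x,v}$.

**Step 2: damping when $\lambda=\infty$.** This phenomenon was found in [DGLM, JM] by boundary layer expansions. We use Huygens' principle instead.

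Let $Q=(0,\operatorname{diam}\Omega+2)\times\Omega$. Suppose $a\in H^1(Q)$ is macroscopic, $u=\theta=0$ on the lateral boundary $\partial_lQ$, and $P\mathcal Ta=0$, that is,
$$\partial_sp+\tfrac53\operatorname{div}u=0,\qquad\partial_su+\nabla p=0,\qquad\partial_s\vartheta=0 .$$
We claim that $a=\Pi a$.

Since $p=\frac52(\theta-\vartheta)$, the differences of $(p,u)$ in $s$ vanish on $\partial_lQ$. Extended by zero, they solve the acoustic system in $\mathbb R^3$. So the differences of $p$ solve a wave equation of speed $\sqrt{5/3}$, and they stay supported in $\bar\Omega$ for a time longer than $\operatorname{diam}\Omega$. By the strong Huygens principle and reversibility, they vanish. Thus $\operatorname{div}u=0$ and $\mathbb Qu=0$. Applying $\mathbb Q$ to the second equation gives $\nabla p=0$, which proves the claim.

By compactness, for each $\eta>0$ all macroscopic $a\in H^1(Q)$ satisfy
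$$\|a-\Pi a\|_{L^2(Q)}\le\eta\|a\|_{H^1(Q)}+C_\eta\big(\|(u,\theta)\|_{L^2(\partial_lQ)}+\|P\mathcal Ta\|_{H^{-1}(Q)}\big).$$
Apply this to the $a$ of (7.1) on consecutive translates of $Q$ in $s=t/\varepsilon$, and sum the squares. Here $P\mathcal Ta=\varepsilon\chi'Pf-P\mathcal Te$, so its contribution tends to zero. With (7.2) we get $a-\Pi a\to0$. Hence $f\to f^*$ in $L^2_{t,x,v}$.

**Step 3: the equation.** We have
$$\varepsilon^{-1}\langle A,f\rangle=\langle\hat A,\Gamma(f,f)-v\cdot\nabla f-\varepsilon\partial_tf\rangle,$$
and likewise for $B$. So, weakly in $L^2_{t,x}$,
$$\varepsilon^{-1}\langle A,f\rangle-\big(u\otimes u-\tfrac13|u|^2I\big)\rightharpoonup-2\sigma\nabla^su^*,\qquad\varepsilon^{-1}\langle B,f\rangle-\tfrac52u\theta\rightharpoonup-\tfrac52\kappa\nabla\theta^* .$$
For $W\in\mathcal V_\lambda$, the boundary term of (2.6) vanishes if $\lambda=\infty$. Otherwise it converges by (7.1) and (2.4). It remains to treat $u\otimes u$ and $u\theta$. For $\lambda=\infty$, Step 2 does this.

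For $\lambda<\infty$ we follow Lions–Masmoudi [LM]. By density we may take $W\in C^1(\bar\Omega)$. Since $\Pi f$ converges strongly and $(P-\Pi)f\rightharpoonup0$, only the self-interaction of $(P-\Pi)f$ matters.

By (7.1), up to a uniformly small $L^2$ error, we may replace $(P-\Pi)f$ by its projection $[p_1,\nabla q,0]$ on finitely many nonconstant Neumann modes. By (2.6), $\varepsilon\partial_tp_1+\frac53\Delta q$ and $\varepsilon\partial_tq+p_1$ tend to zero in $L^2$. Up to errors vanishing in $L^1$,
$$\operatorname{div}(\nabla q\otimes\nabla q)=\nabla\big(\tfrac12|\nabla q|^2-\tfrac3{10}p_1^2\big)-\tfrac35\varepsilon\partial_t(p_1\nabla q),$$
$$\operatorname{div}(p_1\nabla q)=-\tfrac\varepsilon2\partial_t\big(|\nabla q|^2+\tfrac35p_1^2\big).$$
Since $\partial_nq=0$ and $\mathbb Qu_W=0$, these terms contribute nothing in the limit. This proves (1.3).

**Step 4: uniqueness.** By (6.3), (6.4) and (6.6), $f^*$ satisfies the Kato condition. Also $\partial_tf^*\in L^2_t\mathcal V_\lambda'$, so $f^*\in C([0,T];\mathcal H)$.

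Let $z$ be the difference of two Kato solutions with the same data. Let $y=\|z\|^2$, and let $k(t)=o(t^{-1/8})$ be the sum of their $L^4$ norms. Korn's inequality gives
$$y'+c\|z\|_{H^1}^2\le Cy+Ck^2\|z\|_{L^4}^2 .$$
Using $\|z\|_{L^4}\le k$, we get $y\lesssim t^{1/2}$. Using interpolation instead, we get $y'\le C(1+k^8)y$, which is at most $y/(4t)$ for small $t$. So $t^{-1/4}y$ is nonincreasing near $0$ and tends to $0$ there. Thus $y=0$ near $0$, and Gronwall's lemma gives $y\equiv0$.

**Step 5: strong convergence when $Pf_0\in\mathcal H$.** Let $\varepsilon\le t_\varepsilon\to0$. By (6.7) and density, $S(t_\varepsilon)f_0^\perp\to0$. Lemma 6.1 then gives $\limsup\|f(t_\varepsilon)\|\le\|Pf_0\|$. With (7.3), this shows $f(t_\varepsilon)\to Pf_0$ strongly.

Let $0\le\tau_\varepsilon\to0$ and $T'<T$. Put $f_1=f(\cdot+\varepsilon)$, $f_2=f(\cdot+\varepsilon+\tau_\varepsilon)$ and $z=f_2-f_1$. Then $\|z(0)\|\to0$ and
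$$z=Sz(0)+\mathcal B(f_1+f_2,z).$$
As $\eta_*$ is small, $\|z\|_{X_t}\simeq\|Sz(0)\|_{X_t}$ for $t\le T'$. For small $t$ these norms are asymptotically small, by (6.4) and (6.6). On $[t,T']$, $\|S(s)z(0)\|_Y\to0$ by (6.2). Hence $\|z\|_{X_{T'}}\to0$, and Lemma 6.1 gives $\sup_{[0,T']}\|z\|\to0$.

So $f$ is asymptotically equicontinuous in time. By (7.1), its time averages over any fixed length are relatively compact in $L^2$. Therefore $f\to f^*$ in $L^2_{t,x,v}$.

**Step 6: uniformity in time.** In both cases we may assume $\|f(s)\|\to\|f^*(s)\|$ for almost every $s$. Let $t_\varepsilon\to t>0$. By (2.5), for almost every $s<t$,
$$\limsup\|f(t_\varepsilon)\|^2\le\|f^*(s)\|^2+C(\sqrt t-\sqrt s).$$
Let $s\uparrow t$. With (7.3), we obtain $f(t_\varepsilon)\to f^*(t)$ strongly. This is (1.4). If $f_0\in\mathcal H$, the argument also works for $s=t=0$. ∎

## 8. Proof of Theorem 2

Part (a) follows from Lemma 6.2 and Proposition 7.1.

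### Part (b)

Let $t_1>0$ be the right endpoint of an interval to which Proposition 7.1 has been applied. Then $f^\varepsilon(t_1)\to f^*(t_1)\in\mathcal V_\lambda$ strongly. We claim that
$$\limsup_{\varepsilon\to0}\|Sf^\varepsilon(t_1)\|_{X_\tau}\le C\tau^{1/8}\|f^*(t_1)\|_{H^1}\qquad(0<\tau\le1),\tag{8.1}$$
where $C$ depends only on $\Omega,\beta,\lambda$.

By (6.5), $\|S(s)f^\varepsilon(t_1)\|_Y$ is bounded for $s\le1$. So $\varepsilon\|f^\varepsilon(t_1)\|_w\to0$, and the times $s\le s_1$ contribute $O(s_1^{1/8})$. For $s\ge s_1$, use (4.1) on $f^\varepsilon(t_1)-f^*(t_1)$ and (4.2) on $f^*(t_1)$:
$$\|S(s)f^\varepsilon(t_1)\|_Z\le C\|f^*(t_1)\|_{H^1}+o(1).$$
Apply (6.1) and let $s_1\to0$. This proves (8.1).

The norm $\|f^*\|_{H^1}$ is bounded on $[T_0,T]$. By (8.1), Proposition 7.1 can be applied repeatedly, with a fixed time step and with limit data in $\mathcal H$. We reach $T$ in finitely many steps.

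### Part (c)

The normalizations pass to $f^*$ and are preserved by (1.3). They exclude the kernel of the quadratic form in (1.3), which is $\mathbb R\sqrt\mu$ if $\lambda>0$ and $\mathcal N$ if $\lambda=0$. The energy equality and the Korn–Poincaré inequality show that $\|f^*\|$ decreases and that $\int_0^\infty\|f^*\|_{H^1}^2<\infty$.

Given a small $\eta>0$, choose $T$ with $\|f^*(T)\|_{H^1}\le\eta$ and $\int_T^\infty\|f^*\|^2\le\eta^2$. By (8.1) and Proposition 6.3, $f=f^\varepsilon$ is global for small $\varepsilon$, and $\sup_{t\ge T}\|f\|\lesssim\eta$. This proves (1.4) with $T=\infty$.

It remains to show that $\limsup\int_T^\infty\|f\|^2\lesssim\eta^2$. For integers $k\ge1$ put
$$I_k=\int_T^{T+k}\|f\|^2,\qquad\Theta_k=\int_T^{T+k}\|\Gamma(f,f)\|_*^2 .$$
Use (6.8), started at $T$, and bound $\|f(T+j)\|^2$ by (2.5) on the preceding unit interval. This gives
$$\Theta_k\lesssim\sum_{j<k}\eta_j^4\lesssim\eta^2\Big(\eta^2+\sum_{j<k}\|f(T+j)\|^2\Big)\lesssim\eta^2(\eta^2+I_k+\Theta_k).\tag{8.2}$$

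For the converse bound, let $m(t)=P_{\mathcal N}f(t)$ be the orthogonal projection on $\mathcal N$. Put $\tilde f=\chi(f-m)$, with $\chi$ as in (7.1) for the interval $[T,T+k]$. By (2.6), $\varepsilon\|m'\|\lesssim\alpha|Df|_\gamma$. So (2.5) gives, in space-time norms,
$$\|\langle v\rangle^{-1}\mathcal T\tilde f\|^2+\|\tilde f^\perp\|^2\lesssim\eta^2+\Theta_k .$$

Any macroscopic solution of $\mathcal Ta=0$ with $u\cdot n=0$ is a constant element of $\mathcal N$. To see this, use the notation of Lemma 3.1. We have $\nabla z_4=0$, and integrating $\operatorname{div}z'=-3\partial_sz_4$ gives $\partial_sz_4=0$. So $z'$ is rigid. Then $\partial_sz'=-\nabla z_0$ is a solenoidal tangent gradient, hence zero.

By compactness, on $(0,1)\times\Omega$ and for each $\iota>0$,
$$\|a\|\le\iota\|a\|_{H^1}+C_\iota\big(\|\mathcal Ta\|_{H^{-1}}+\|u\cdot n\|_{L^2((0,1)\times\partial\Omega)}+\|P_{\mathcal N}a\|\big).$$
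Apply this on consecutive cylinders to the decomposition $\tilde f=a+e$ of Lemma 3.1. The function $\tilde f$ has zero mass flux and $P_{\mathcal N}\tilde f=0$, so the last two terms are controlled by $e$. After absorption,
$$\|\tilde f\|^2+\|a\|_{H^1}^2\lesssim\eta^2+\Theta_k ,$$
and the same bound holds for the squared trace norm of $e$ in (3.1).

Next, (2.6) gives
$$\tfrac12\tfrac d{dt}\|m\|^2=-\tfrac\alpha\varepsilon\big(|Dm|_\gamma^2+((f-m)_+,Dm)_\gamma\big).$$
Since $m\perp\sqrt\mu$, we have $|Dm|_\gamma\gtrsim\|m\|$. Integrating over $[T+\varepsilon,T+k-\varepsilon]$ yields
$$I_k\lesssim\eta^2+\Theta_k+\frac\varepsilon\alpha\|m(T+\varepsilon)\|^2.\tag{8.3}$$

We bound the last term in each regime.

* If $\lambda>0$, it is $O(\eta^2)$.
* If $\lambda=0$ and $\alpha=0$, then $m\equiv0$ and the term is absent.
* If $\lambda=0$ and $\alpha>0$, integrate (2.6) from $m(0)=0$. Use the trace bounds of (7.1) where the cutoffs equal $1$. Use (2.5) on the finitely many remaining intervals of length $\varepsilon$. This gives $\|m(T+\varepsilon)\|\le C_T(\alpha/\varepsilon+\sqrt\alpha)$. The term is then $O(\alpha/\varepsilon+\varepsilon)$, which tends to zero.

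For small $\eta$ and $\varepsilon$, (8.2) and (8.3) give $I_k\lesssim\eta^2$ uniformly in $k$. This completes the proof. ∎
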